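\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\np}{\mathsf{p}}
\newcommand{\gi}{\mathsf{g}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\title{Almost Every System with Fading Memory Has a Periodic Worst Case:\\ A Symbolic Dynamics Approach to the Generic Finiteness Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

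\begin{document}
\maketitle

\begin{abstract}
We study linear systems whose matrices depend, with exponentially fading weights, on the past and the future of a switching sequence drawn from a sofic shift. We prove that, in every dimension, almost every such system attains its maximal growth rate along a periodic sequence. More precisely, an arbitrarily small random gain gives any system with nonzero growth rate, with probability one, an optimal periodic orbit which is unique and survives further perturbation. No invertibility, positivity, irreducibility or bunching is assumed.

This is the fading-memory form of Maesumi's generic finiteness conjecture, and a matrix form of the Hunt--Ott conjecture. The proof is an analysis of the De Bruijn graphs of the worst-case sequences.

As a consequence, on shifts of finite type almost every system has a quadratic sequence-dependent Lyapunov function at exactly its growth rate, and the criteria combining memory and future converge exponentially fast.
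\end{abstract}

\section{Introduction}
The stability of a switched linear system is decided by its worst switching sequence. The same holds for the wider class of \emph{sequence-dependent} systems of Della Rossa and Jungers~\cite{DRJ},
\begin{equation}\label{eq:system}
x(t+1)=A(\sigma^tz)\,x(t),\qquad x(t)\in\R^d,\quad z\in Z,
\end{equation}
where $Z$ is a sofic shift, $\sigma$ is the shift map, and $A(z)$ may depend on the whole sequence $z$. Such a dependence appears, for instance, when a controller stores or anticipates the active mode. The maximal growth rate $\rho(A)$ of~\eqref{eq:system} extends the constrained joint spectral radius.

Upper bounds on $\rho(A)$ come from multiple Lyapunov functions arranged along a graph~\cite{LD,AJPR,PEDJ}. In~\cite{DRJ} these are interpreted as functions of finitely many past and future symbols, and quadratic functions of the whole sequence are shown to certify every rate strictly larger than $\rho(A)$. Lower bounds come from periodic sequences. A central question is whether these bounds are attained. Lagarias and Wang~\cite{LW} conjectured that every switched system has a periodic worst case. This \emph{finiteness conjecture} is false~\cite{BM,BTV}. Yet exact algorithms, which need an optimal periodic sequence in order to stop, succeed routinely~\cite{GP}, and Maesumi~\cite{Mae} conjectured that the counterexamples have measure zero.

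A parallel question has shaped ergodic optimization, which corresponds to $d=1$. Hunt and Ott~\cite{HO} conjectured that optimal orbits are periodic with probability one. Contreras~\cite{Con} proved periodicity for an open and dense set of Lipschitz functions; see~\cite{HJXZ} for more general shifts. After partial results in~\cite{BZ,DLZ}, the probabilistic statement on shifts of finite type was recently obtained by Hao, Koval and Li~\cite{HKL}. Bochi~\cite[Section~3]{Boc} asked how complex the optimal measures of a typical \emph{matrix} cocycle are. The published answers we know of give zero entropy for classes of $2\times2$ cocycles~\cite{BR,Moh}, uniqueness for generic cocycles~\cite{LT}, and fast periodic approximation under bunching assumptions~\cite{BG}. The scalar arguments do not carry over, because they need perturbations which are as large as any long-range effect of the symbols. For $d\ge2$ the direction of the state also stores the past, and it may forget it far more slowly than the perturbations do.

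In this paper we prove that the worst case of~\eqref{eq:system} is almost surely periodic, for every sofic shift, every dimension and every exponential rate of fading. We then deduce that the converse Lyapunov theorem of~\cite{DRJ} almost surely holds at the critical rate itself. The proof has three steps. First, a random scalar gain forces all cycles of the De Bruijn graphs of a worst-case shift to have the same statistics. Second, an infinite shift with this property has linear complexity along a sequence of scales, and contains long words around which the same pasts and futures are paired in two different ways. Third, the two pairings must have almost the same growth, and a random matrix gain makes this coincidence improbable.

\noindent\textbf{Outline:}
Section~\ref{sec:prelim} collects preliminaries and Section~\ref{sec:main} states the results. The first two steps are carried out in Section~\ref{sec:graphs}, and the third in Section~\ref{sec:cross}. Section~\ref{sec:examples} gives examples. Some technical proofs are placed in the Appendix.

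\paragraph{Notation}
The set of positive definite $d\times d$ matrices is $\mathbb S^d_+$. Norms are Euclidean, $\wedge^q$ is the $q$-th exterior power, and $z_{[i,j]}$ is the word $z_i\cdots z_j$. The letter $C$ denotes positive constants, which may change from line to line but never depend on the lengths of the words or products considered.

\section{Preliminaries}\label{sec:prelim}
\subsection{Shift Spaces and De Bruijn Graphs}
We follow~\cite{LM}. Let $\Sigma$ be a finite alphabet. Throughout, $Z\subseteq\Sigma^\Z$ is a nonempty \emph{sofic shift}, that is, the set of labels of the bi-infinite walks in a finite labeled graph. The graph can be chosen deterministic. We fix $\theta\in(0,1)$ and the distance $\dist(z,z')=\theta^{\min\{|i|\,:\,z_i\ne z'_i\}}$. For a shift $X$, we write $\cL(X)$ for its set of words and $\cL_K(X)$ for those of length $K$.

\begin{defn}[De Bruijn Graphs]
The graph $\Gamma_K$ of a shift $X$ has node set $\cL_K(X)$, and each word of $\cL_{K+1}(X)$ is an edge from its prefix to its suffix. Its walks define a shift of finite type $X_K\supseteq X$. We denote by $\np(K)$ its number of nodes and by $\gi(K)$ the length of its shortest closed path.
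\end{defn}

We use the following standard facts. The functions $\gi\le\np$ are nondecreasing, and two occurrences of a word of length $K$ in a point of $X_K$ are at least $\gi(K)$ apart. The entropy of $X_K$ tends to that of $X$. A closed path defines a periodic sequence, and thus gives a frequency to every word. On words of length at most $K+1$, every invariant measure of $X_K$ is a convex combination of the frequencies of simple cycles. If $X$ is minimal, then $\Gamma_K$ is strongly connected and invariant measures have full support in $X$. In that case, either $X$ is a periodic orbit or $\np(K+1)>\np(K)$ for all $K$.

\begin{lemma}\label{lem:basic}
If $X\subseteq Z$ is a minimal shift, then $X_K\subseteq Z$ for large $K$, and $\gi(K)=e^{o(K)}$.
\end{lemma}
The second assertion is due to Bressaud and Quas~\cite{BQ}. Both are proved in Appendix~\ref{app:basic}.

\subsection{Growth Rates and Invariant Measures}
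Let $\cH_\theta$ be the Banach space of Lipschitz maps $A:Z\to\R^{d\times d}$. We call its elements \emph{systems with fading memory}. Since $\theta$ is arbitrary, all H\"older maps are covered. A switched system, for which $A(z)$ depends only on $z_0$, lies in $\cH_\theta$ for every $\theta$. With $A^{(n)}(z)=A(\sigma^{n-1}z)\cdots A(z)$, and for an invariant probability measure $\nu$, set
\[
\rho(A)=\lim_{n\to\infty}\sup_{z\in Z}\|A^{(n)}(z)\|^{1/n},\qquad
\Lambda(A,\nu)=\lim_{n\to\infty}\frac1n\int\log\|A^{(n)}\|\,d\nu .
\]
Besides Kingman's theorem and the variational principle for entropy, we need two known results.
\begin{itemize}[leftmargin=*]
\item For every continuous matrix-valued map on a shift, $\log\rho(A)=\max_\nu\Lambda(A,\nu)$~\cite[Theorem~A.3]{Mor13}.
\item (Ma\~n\'e's lemma, see~\cite{Bou}.) If $f$ is a H\"older function on an irreducible shift of finite type, there is a H\"older function $h$ with $f+h-h\circ\sigma\le\max_\nu\int f\,d\nu$.
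\end{itemize}

\section{Sequence-Dependent Systems with a Periodic Worst Case}\label{sec:main}
\begin{defn}[Finiteness Property]
Let $O$ be a periodic orbit, of least period $p$, with invariant measure $\mu_O$. It is \emph{optimal} if $\Lambda(A,\mu_O)=\log\rho(A)$, that is, if $A^{(p)}(o)$ has spectral radius $\rho(A)^p$ for $o\in O$. The system has the \emph{finiteness property} if it has an optimal periodic orbit.
\end{defn}

To give a meaning to ``almost every'', we use random series of the kind introduced in~\cite{BZ}.

\begin{defn}[Random Gain]\label{def:gain}
Fix $0<\eps\le1/(4d)$ and put $\eps_n=\eps\theta^n/n^2$. For $n\ge1$ and $u\in\Sigma^{2n+1}$, let $[u]=\{z:z_{[-n,n]}=u\}$. Let the number $\xi_u$ and the entries of the $d\times d$ matrix $B_u$ be uniform in $[-\eps_n,\eps_n]$, all these variables being independent. Given $A\in\cH_\theta$, set
\[
\xi=\sum_u\xi_u1_{[u]},\qquad B=\sum_uB_u1_{[u]},\qquad \wt A=e^{\xi}(I+B)A .
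\]
\end{defn}
Both series converge in the Lipschitz norm. We always have $\|B(z)\|\le1/2$, and $\wt A-A$ has norm $O(\eps)$ in $\cH_\theta$.

\begin{thm}[Almost Sure Finiteness]\label{thm:main}
For every $A\in\cH_\theta$, the system $\wt A$ has the finiteness property with probability one.
\end{thm}
The proof occupies Sections~\ref{sec:graphs} and~\ref{sec:cross}. The next statement shows that the optimal orbit is robust and comes with an exact certificate.

\begin{thm}[Robustness and Exact Converse Lyapunov Result]\label{thm:lock}
Let $A\in\cH_\theta$ with $\rho(A)>0$. With probability one, there are a periodic orbit $O$ and a neighborhood of $\wt A$ in $\cH_\theta$ in which every system $A'$ has the following properties.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item The measure $\mu_O$ is the only invariant measure with $\Lambda(A',\nu)=\log\rho(A')$.
\item If $Z$ is of finite type, there is a H\"older continuous $Q:Z\to\mathbb S^d_+$ such that
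\begin{equation}\label{eq:lyap}
A'(z)^\top Q(\sigma z)A'(z)\preceq\rho(A')^2\,Q(z)\qquad\forall z\in Z.
\end{equation}
\end{enumerate}
\end{thm}
The proof is given in Appendix~\ref{app:lock}. To state the algorithmic consequence, let $\rho_K(A)$ be the infimum of the $\gamma$ for which $A(z)^\top Q(\sigma z)A(z)\preceq\gamma^2Q(z)$ holds on $Z$, for some $Q:Z\to\mathbb S^d_+$ depending only on $z_{[-K,K-1]}$. This is the quadratic criterion of the mixed memory/future graph $\mathcal G_{2K,K}(Z)$ of~\cite{DRJ}.

\begin{cor}\label{cor}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The conclusions of Theorem~\ref{thm:lock} hold on an open and dense subset of $\cH_\theta$.
\item Let $\rho(A)>0$, and keep only the terms with $n\le K$ in Definition~\ref{def:gain}. The probability that the resulting system satisfies these conclusions tends to one as $K\to\infty$.
\item If $Z$ is of finite type and $\rho(A)>0$, then almost surely there are $C,a>0$ such that $0\le\rho_K(\wt A)-\rho(\wt A)\le Ce^{-aK}$ for all $K$.
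\end{enumerate}
\end{cor}
\begin{proof}
The conclusions are open by their form. For all but finitely many $\delta$, the product of $A+\delta I$ along a given periodic orbit is invertible, so $\rho(A+\delta I)>0$. Taking $\delta$ and $\eps$ small gives (a). Item (b) follows from openness and the convergence of the series. For (c), replace $Q$ in~\eqref{eq:lyap}, on each cylinder, by its value at one point of the cylinder.
\end{proof}

\begin{rmk}[Scope]
For $d=1$ and $A=e^f$, we obtain prevalence in the sense of~\cite{HSY}, as in~\cite{HKL}. For matrices, translation is replaced by multiplication by the gain. If $A$ is a switched system, then $\theta$ can be as small as one likes, and the systems in Corollary~\ref{cor}(b) have finite memory. Our proof does use gains of unbounded memory. It therefore does not settle Maesumi's original conjecture, in which only the finitely many matrices of a memoryless system vary.
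\end{rmk}

\section{The Optimal Shift and its De Bruijn Graphs}\label{sec:graphs}
\subsection{Construction of an Optimal Shift}
We first find a set of worst-case sequences on which the products are almost of rank one, after passing to an exterior power. For switched systems this device is due to Morris~\cite{Mor10}, and under bunching it appears in~\cite{BG}. The next lemma, proved in Appendix~\ref{app:bounded}, replaces the extremal norms used there.

\begin{lemma}[Bounded Products]\label{lem:bounded}
Let $A\in\cH_\theta$, in any dimension, satisfy $\rho(A)\le1$. Let $\phi:Z\to[0,1]$ and $\phi_n=\sum_{j<n}\phi\circ\sigma^j$. Suppose that, for all $n$,
\[
\|A^{(n)}\|\le Ce^{\eta\phi_n},\qquad\|{\wedge^2}A^{(n)}\|\le Ce^{-\gamma\phi_n},\qquad\text{where } 0<20\eta\le\min\{\gamma,\log(1/\theta)\}.
\]
Then $\sup_{n,z}\|A^{(n)}(z)\|<\infty$.
\end{lemma}

\begin{prop}[Optimal Shift]\label{prop:shift}
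Let $A\in\cH_\theta$ with $\rho(A)>0$. There are $q\in\{1,\dots,d\}$, a minimal shift $X\subseteq Z$, and a continuous splitting $\R^d=E^u(x)\oplus E^s(x)$ over $X$ with $\dim E^u=q$, such that
\[
A(x)E^u(x)=E^u(\sigma x),\qquad A(x)E^s(x)\subseteq E^s(\sigma x),
\]
and the following holds. Let $\Pi$ be the $q$-th exterior power of the projection onto $E^u$ along $E^s$. Put $\hat A=\rho(A)^{-q}\wedge^qA$ and $N=\hat A(I-\Pi)$. Then, on $X$,
\[
C^{-1}\le\|\hat A^{(n)}\Pi\|\le C,\qquad \kappa_*:=\lim_{n\to\infty}\sup_{x\in X}\|N^{(n)}(x)\|^{1/n}<1 .
\]
\end{prop}
\begin{proof}
Let $q$ be maximal with $\rho(\wedge^qA)=\rho(A)^q$. Since $\|{\wedge^2}(\wedge^qT)\|=\|{\wedge^{q-1}}T\|\,\|{\wedge^{q+1}}T\|$ for every matrix $T$, we have $\rho(\wedge^2\hat A)<1$. By Lemma~\ref{lem:bounded} with $\phi\equiv1$, all products of $\hat A$ have norm at most some $M$. For each $n$, some product of length $n$ has norm at least $1$, and its subproducts then have norm at least $M^{-2}$. By compactness there is a minimal shift $X$ on which all products have norm in $[M^{-2},M]$.

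On $X$ the second singular value of $\hat A^{(n)}$ is exponentially small. Hence the top left singular line of $\hat A^{(n)}(\sigma^{-n}x)$ and the top right singular line of $\hat A^{(n)}(x)$ form uniformly Cauchy sequences. Their limits are continuous invariant lines of vectors and of covectors, spanned by unit elements $u(x)$ and $\ell(x)$. The bound $\|\hat A^{(2n)}(\sigma^{-n}x)\|\ge M^{-2}$ gives $|\ell(x)u(x)|\ge C^{-1}$, and therefore $|\hat A^{(n)}u|\ge C^{-1}$. The bound on $\wedge^2\hat A^{(n)}$ then gives exponential decay on $\ker\ell$. Finally, $u$ and $\ell$ are limits of decomposable elements. So $u$ spans $\wedge^qE^u$, and $\ell$ is a determinant on $\R^d/E^s$, for subspaces as in the statement.
\end{proof}

We call $X$ an \emph{optimal shift}. Every invariant measure on $X$ satisfies $\Lambda(A,\nu)\ge\frac1q\Lambda(\wedge^qA,\nu)=\log\rho(A)$. Theorem~\ref{thm:main} is trivial when $\rho(\wt A)=0$, so it suffices to show that optimal shifts of $\wt A$ are almost surely finite. We work near $X$ in coordinates, using the following version of Ruelle's analyticity argument~\cite{Rue}.

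\begin{lemma}\label{lem:analytic}
Let $0<\kappa_0<\kappa<1$. Let $\cM_r$ be the convex open $r$-neighborhood of $\{\diag(1,P):\|P\|\le\kappa_0\}$ in $\mathbb C^{D\times D}$. For some $r>0$, the following hold for sequences $(M_l)_{l\in\Z}$ in $\cM_{2r}$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The function $F_T=\log(M_T\cdots M_{-T})_{11}$ is holomorphic. Uniformly in $T$, its derivatives with respect to $M_i$ and $M_j$ satisfy $\|\partial_iF_T\|\le C$ and $\|\partial_i\partial_jF_T\|\le C\kappa^{|i-j|}$.
\item There are columns $u_l$ with first entry $1$, rows $\ell_l$, and numbers $\lambda_l$, close to $e_1$, $e_1^\top$ and $1$, such that $\ell_lu_l=1$, $M_lu_l=\lambda_lu_{l+1}$ and $\ell_{l+1}M_l=\lambda_l\ell_l$. Their derivatives with respect to $M_i$ are $O(\kappa^{|l-i|})$. The matrices $N_l=\lambda_l^{-1}M_l-u_{l+1}\ell_l$ satisfy $\|N_j\cdots N_{i+1}\|\le C\kappa^{j-i}$.
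\item If $i<j$ and $M_i,M_j$ are replaced by $(I+tH)M_i$ and $(I+t'H')M_j$, then at $t=t'=0$
\begin{equation}\label{eq:cumulant}
\lim_{T\to\infty}\partial_t\partial_{t'}F_T=\ell_{j+1}H'N_j\cdots N_{i+1}Hu_{i+1}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
For small $r$, each $M\in\cM_{3r}$ acts projectively on $\{(1,v):|v|\le\sqrt r\}$ as a self-map with derivative of norm at most $\kappa$, and the first entry of $M(1,v)^\top$ is close to $1$. The same holds for $M^\top$. Composing these contractions from $-\infty$ and from $+\infty$ gives (ii). Indeed, up to bounded factors, $N_j\cdots N_{i+1}$ is the derivative of such a composition.

Starting instead from $e_1$ at times $-T$ and $T+1$ gives finite versions of $u_l,\ell_l,\lambda_l$, with $F_T=\sum_l\log\lambda_l$. We have $\partial_jF_T(H)=\ell_{j+1}Hu_j/\ell_{j+1}M_ju_j$. This is bounded, and it depends on $M_i$, for $i<j$, only through $u_j$. Together with Cauchy's estimate for $i=j$, this proves (i). For (iii), differentiate $\log\big(\ell_{j+1}(I+t'H')M_j\cdots M_{i+1}(I+tH)u_{i+1}\big)$.
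\end{proof}

\begin{defn}[Charts]
A \emph{chart} consists of an integer $q\le d$, a shift of finite type $Y\subseteq Z$, rationals $\sqrt\theta<\kappa_0<\kappa<1$, and locally constant maps $\Theta:Y\to GL_D(\mathbb Q)$ and $\tau:Y\to\mathbb Q\setminus\{0\}$, where $D=\binom dq$. A system $A$ \emph{fits} the chart if, with $r$ as in Lemma~\ref{lem:analytic},
\[
M_A(y):=\tau(y)^{-1}\,\Theta(\sigma y)\,({\wedge^q}A(y))\,\Theta(y)^{-1}\in\cM_r\qquad\forall y\in Y .
\]
\end{defn}
There are countably many charts. Applying Lemma~\ref{lem:analytic} to $M_l=M_A(\sigma^ly)$ defines $F_T(y)$, $u_l(y)$, $\ell_l(y)$, $\lambda_l(y)$ and $N_l(y)$. Since $\kappa>\theta$, part (ii) and linear interpolation give:
\begin{equation}\label{eq:holder}
u_0,\ \ell_0,\ \lambda_0,\ N_0\ \text{ vary by $O(\kappa^t)$ when $y_{[-t,t]}$ is fixed.}
\end{equation}
The H\"older function $f_A=\log|\tau\lambda_0|$ satisfies $\int f_A\,d\nu=\Lambda(\wedge^qA,\nu)$ for every invariant measure $\nu$ on $Y$.

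\begin{lemma}\label{lem:chart}
Let $X$ be an optimal shift of $A$, and let $\max\{\kappa_*,\sqrt\theta\}<\kappa_0<\kappa<1$ be rational. For all large $K$, the system fits a chart with these rates and with $Y=X_K$. Moreover, there are H\"older functions $h$ and $\Delta$ on $Y$ with
\begin{equation}\label{eq:mane}
f_A=q\log\rho(A)+h\circ\sigma-h-\Delta,\qquad\Delta\ge0,\qquad\Delta|_X=0 .
\end{equation}
\end{lemma}
\begin{proof}
Divide $\wedge^qA$ by its multiplier along a continuous unit section of the range of $\Pi$. On $\ker\Pi$, the resulting products have growth rate $\kappa_*$, so each factor has norm at most $\kappa_0$ in a suitable continuous Euclidean metric. Since $X$ is totally disconnected, this bundle has a continuous orthonormal frame. Approximate the frame and the multiplier by locally constant rational maps. These extend to a neighborhood of $X$, and $X_K\subseteq Z$ by Lemma~\ref{lem:basic}.

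We have $\int f_A\,d\nu\le q\log\rho(A)$, with equality for measures on $X$. These measures have full support in $X$, so Ma\~n\'e's lemma gives~\eqref{eq:mane}.
\end{proof}

\subsection{Equal Statistics along Cycles}
\begin{defn}[Rigid Shifts]
A minimal shift is \emph{rigid} if there is an integer $\omega\ge2$ such that, for all large $j$, all closed paths of $\Gamma_{\omega j}$ give the same frequency to each word of length $j+1$.
\end{defn}
The next result is close to the ``uniform concentration'' principle of~\cite{HKL}. It uses the same kind of one-parameter convexity argument as~\cite{DLZ,HKL}.

\begin{prop}\label{prop:rigid}
Almost surely, every optimal shift of $\wt A$ is rigid and has zero entropy.
\end{prop}
\begin{proof}
Fix $u\in\Sigma^{2j+1}$ and all coefficients except $t=\xi_u$, and assume $\rho(\wt A)>0$. The function $b(t)=\log\rho(\wt A)$ is convex on $\R$, with slopes in $[0,1]$, and $\Lambda(\wt A,\nu)$ is affine in $t$ with slope $\nu[u]$. If $\Lambda(\wt A,\nu)\ge b(t)-\delta$ and $\vartheta>0$, then
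\[
\frac{b(t)-b(t-\vartheta)-\delta}{\vartheta}\le\nu[u]\le\frac{b(t+\vartheta)-b(t)+\delta}{\vartheta}.
\]
The second difference $b(t+\vartheta)-2b(t)+b(t-\vartheta)$ is nonnegative, with integral at most $\vartheta^2$. Take
\[
\eta=e^{-j}|\Sigma|^{-2j-1},\qquad\vartheta=\eta\,\eps_j|\Sigma|^{-2j-1}j^{-2},\qquad\delta=\vartheta\eta/4 .
\]
By Markov's inequality, the above interval has length at most $\eta$, except with probability $|\Sigma|^{-2j-1}j^{-2}$. We sum over $u$ and apply the Borel--Cantelli lemma. For a constant $R$, we obtain that almost surely, for all large $j$, any two measures with $\Lambda(\wt A,\nu)\ge\log\rho(\wt A)-e^{-Rj}$ have distributions on $\Sigma^{j+1}$ within $e^{-j}$ in the $\ell^1$ norm.

Let $X$ be an optimal shift. By~\eqref{eq:mane}, every invariant measure on $X_K$ has $\Lambda(\wt A,\nu)\ge\log\rho(\wt A)-Ce^{-aK}$, for some $a>0$. So the previous conclusion applies to all measures on $X_{\omega j}$, for a suitable $\omega$. Compare any measure on $X$ with a shortest cycle of $\Gamma_{\omega j}$. Up to mass $e^{-j}$, it is carried by $\gi(\omega j)=e^{o(j)}$ words of length $j+1$, so its entropy is zero. Hence $\np(K)=e^{o(K)}$.

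The frequencies along simple cycles of $\Gamma_{\omega j}$ are thus rationals with denominators $e^{o(j)}$. Those of a given word differ by at most $e^{-j}$, so they are equal. Finally, closed paths decompose into simple cycles.
\end{proof}

\subsection{Linear Complexity and Crossings}
In this subsection $X$ is any \emph{infinite} rigid shift, and the arguments are deterministic. By rigidity, $X$ has a unique invariant measure $\mu$, and every closed path of $\Gamma_{\omega j}$ has the frequencies of $\mu$ on words of length $j+1$. In particular it contains all these words. Thus, for large $j$ and $u\in\cL_j(X)$,
\begin{equation}\label{eq:girth}
\np(j+1)\le\gi(\omega j),\qquad\gi(j)>j/\omega,\qquad1/\gi(\omega j)\le\mu[u]\le1/\gi(j).
\end{equation}

\begin{lemma}[Linear Scales]\label{lem:linear}
There is $C_1$ such that $\np(\omega L)\le C_1L$ for infinitely many $L$.
\end{lemma}
We call such an $L$ a \emph{linear scale}.
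\begin{proof}
Let $j$ be large and $K\ge\omega j$. We claim that two nodes of $\Gamma_K$ are joined by at most one path of length less than $\gi(j)$. Take two such paths, of lengths $l$ and $l'$, and close them with a common return path. By rigidity, the numbers of times their projections to $\Gamma_j$ use an edge $u$ differ by $(l-l')\mu[u]$. This is an integer of modulus less than $1$, so $l=l'$ and the two projections use the same edges. They are simple paths with the same origin, hence they coincide. So do the original paths.

Consequently, a path of length $\gi(j)-1$ with a given origin is determined by the last edge it takes out of a node of out-degree at least two, if there is one. There are at most $3(\np(K+1)-\np(K))$ such paths. Let $H(n)$ be the entropy of $\mu$ on words of length $n$, which is a concave function of $n$. The stationary Markov chain on $\Gamma_K$ defined by $\mu$ has entropy $H(K+1)-H(K)$ per step. Therefore
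\begin{equation}\label{eq:moore}
(\gi(j)-1)\,\big(H(K+1)-H(K)\big)\le\log\big(3(\np(K+1)-\np(K))\big).
\end{equation}
By~\eqref{eq:girth}, $e^{H(n)}\le\np(n)\le\gi(\omega n)\le e^{H(\omega n)}$ for large $n$. Put $\Omega=2\omega^3$, $n=\Omega^i$ and $j=\omega n$. Choose $K\in[\omega^2n,2\omega^2n)$ with $\np(K+1)-\np(K)\le\np(2\omega^2n)/n\le e^{H(\Omega n)}/n$. By concavity, $H(K+1)-H(K)\ge(H(\Omega^2n)-H(\Omega n))/(\Omega^2n)$. With $h_i=H(\Omega^i)-i\log\Omega$, inequality~\eqref{eq:moore} gives
\[
(e^{h_i}-1)(h_{i+2}-h_{i+1}+\log\Omega)\le\Omega^2\big(h_{i+1}+\log(3\Omega)\big).
\]
Suppose $h_i\to\infty$. Then, for all $i\ge i_0$, the inequality $h_{i+2}\ge h_{i+1}$ implies $h_{i+1}\ge e^{h_i/2}>h_i$. The premise holds for infinitely many $i$, so by descending induction it holds for all $i\ge i_0$. Then $h_i$ grows like a tower of exponentials, which contradicts $h_i\le\Omega^i\log|\Sigma|$. Hence $h_i$ is bounded above along a subsequence, and we take $L=\Omega^i/\omega^2$.
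\end{proof}

\begin{defn}[Crossings]
A \emph{crossing} in a shift $Y$, with \emph{core} $w$, \emph{depth} $s$ and \emph{order} $m$, consists of words $a_i,b_i$ of length $s$, for $i\in\Z/m\Z$, such that
\[
a_iwb_i\in\cL(Y)\quad\text{and}\quad a_{i+1}wb_i\in\cL(Y)\qquad\forall i .
\]
The first $m$ words are counted positively and the other $m$ negatively. The \emph{index} of a word $a^*wb^*$ is the signed number of these $2m$ words that contain it around the core.
\end{defn}

\begin{prop}\label{prop:crossing}
There are $\alpha>0$ and $m_0$ such that, along an unbounded sequence of linear scales $L$, the shift $X$ contains a crossing of order at most $m_0$ with the following properties. Its core has length $k\in[\alpha L,L/2]$, and its depth is $s\in[\alpha k,k]$. Some word $a^*wb^*$ with $|a^*|=|b^*|=s_0=o(k)$ has nonzero index.
\end{prop}
\begin{proof}
\emph{Step 1: two cycles with different statistics.}
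Suppose that all closed paths of $\Gamma_{n+t}$ give the same frequencies to words of length $n+1$. Then a shortest one uses every edge of $\Gamma_n$. It visits a node of out-degree at least two twice, so $\gi(n+t)\ge2\gi(n)$. But $\gi$ grows by a factor at most $4\omega C_1$ on $[L/4,L/2]$. Hence, for $t=\lfloor\alpha_1L\rfloor$ with a small constant $\alpha_1$, there are $n\in[L/4,L/2-t]$ and two closed paths of $\Gamma_{n+t}$ whose frequencies differ on some word of length $n+1$.

Let $\zeta$ be the difference of their frequencies. It satisfies $\zeta(u)=\sum_{c\in\Sigma}\zeta(cu)=\sum_{c\in\Sigma}\zeta(uc)$, and on words of length at most $n+t+1$ it is supported in $\cL(X)$. Let $v$ be a shortest word with $\zeta(v)\ne0$, and let $l=|v|$. Then $l\le n+1$, and $l>L/(4\omega)$ by rigidity.

\emph{Step 2: the core.}
Call a word \emph{special} if it has two one-letter extensions in $\cL(X)$ on the same side. Since $\np(L)\le C_1L$, there is $j\in[l/4,l/2]$ with $\np(j+1)-\np(j)\le C$. There are then boundedly many special words of length $j$, and by~\eqref{eq:girth} each occurs boundedly many times in $v$. For each occurrence, record the numbers of letters of $v$ before it and after it.

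This gives a bounded list of integers. Along a subsequence of scales, each entry is either $o(L)$ or at least a fixed multiple of $L$. We can thus choose $1\le s_0=o(L)$ and $s=\lfloor\alpha_2L\rfloor$, with $\alpha_2>0$ constant, such that $2s\le t$, $s\le l/8$, and no entry lies in $(s_0,s_0+s]$. Write $v=a^*wb^*$ with $|a^*|=|b^*|=s_0$, and put $k=|w|$.

By this choice, each of the last $s$ letters of $w$ is forced by the $j$ letters before it. Let $w^-$ be $w$ without these $s$ letters. For $|a|=s$ we get $\zeta(aw)=\zeta(aw^-)=0$, because $|aw^-|=k<l$. Symmetrically, $\zeta(wb)=0$ for $|b|=s$.

\emph{Step 3: the crossing.}
The matrix $(\zeta(awb))_{|a|=|b|=s}$ thus has zero row and column sums. It is a linear combination of simple alternating cycles in the bipartite graph of its support, and each such cycle is a crossing in $X$. The entries for which $awb$ contains $v$ around the core sum to $\zeta(v)\ne0$. So $v$ has nonzero index in one of these crossings. Its order is at most the number of words $a$ with $aw\in\cL(X)$. All these words $aw$ occur in a shortest cycle of $\Gamma_{\omega L}$, so their number is at most $C_1L/\gi(k)\le C$.
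\end{proof}

\section{Crossings Are Improbable}\label{sec:cross}
\subsection{The Value of a Crossing}
Fix a chart, and consider crossings in $Y$ whose core length $k$ is large compared with the memories of $Y$, $\Theta$ and $\tau$. Extend the words $a_i$ and $b_i$ to one-sided sequences $\bar a_i$ and $\bar b_i$, by a fixed rule, so that all the points $\bar a_iw\bar b_{i'}$ lie in $Y$. The core occupies the positions $0,\dots,k-1$. Put $y_i^+=\bar a_iw\bar b_i$ and $y_i^-=\bar a_{i+1}w\bar b_i$. The \emph{value} of the crossing is
\begin{equation}\label{eq:value}
\Phi=\lim_{T\to\infty}\sum_i\big(F_T(y_i^+)-F_T(y_i^-)\big)=\sum_{l\in\Z}\sum_i\big(f_A(\sigma^ly_i^+)-f_A(\sigma^ly_i^-)\big).
\end{equation}
The series converges because $f_A$ is H\"older, and each past and each future appears once with each sign. The two expressions agree because $F_T=\sum_{|l|\le T}\log\lambda_l+\log(\ell_{-T}e_1)+o(1)$, and the boundary terms and the terms $\log|\tau|$ cancel for the same reason.

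\begin{lemma}\label{lem:cross}
Let $i\le j$, and let $M^{00},M^{01},M^{10},M^{11}$ be sequences in $\cM_{2r}$ such that, for $c\in\{0,1\}$ and all $l$,
\[
\|M^{0c}_l-M^{1c}_l\|\le C\min\{1,\theta^{l-i}\},\qquad\|M^{c0}_l-M^{c1}_l\|\le C\min\{1,\theta^{j-l}\}.
\]
Then $|F_T(M^{00})-F_T(M^{01})-F_T(M^{10})+F_T(M^{11})|\le C\kappa^{j-i}$.
\end{lemma}
\begin{proof}
Interpolate bilinearly and integrate the mixed derivative. By Lemma~\ref{lem:analytic}(i), it is at most
\[
C\sum_l\min\{\theta^{l-i},\theta^{j-l}\}+C\sum_{l,l'}\kappa^{|l-l'|}\min\{1,\theta^{l-i}\}\min\{1,\theta^{j-l'}\}\le C\theta^{(j-i)/2}+C\kappa^{j-i}.
\]
We conclude since $\kappa>\sqrt\theta$.
\end{proof}

The sum of the $F_T$ in~\eqref{eq:value} is a sum of $m$ such four-term differences, obtained by comparing each $\bar b_i$ with $\bar b_1$. The next lemma extends the cross-ratio inequality of~\cite{BR} for optimal sequences.

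\begin{lemma}[Optimal Crossings Are Almost Neutral]\label{lem:neutral}
In a chart given by Lemma~\ref{lem:chart}, a crossing in $X$ of order $m$ and depth $s$ satisfies $|\Phi|\le Cm\kappa^{k+s}$.
\end{lemma}
\begin{proof}
Changing one of the extensions $\bar a_i$ or $\bar b_i$ changes $\Phi$ by a four-term difference, among points that share a word of length $k+s$. By Lemma~\ref{lem:cross}, this change is $O(\kappa^{k+s})$. We can choose the extensions so that every $y_i^+$ lies in $X$, and then~\eqref{eq:mane} gives $\Phi=\sum_{l,i}\Delta(\sigma^ly_i^-)\ge0$. We can also choose them so that every $y_i^-$ lies in $X$, and then $\Phi\le0$.
\end{proof}

\subsection{Lower Bounds for Random Systems}
We now show that the value of a crossing is not small when some coefficient of the gain acts on it. As in~\cite{HKL}, the union bound is made possible by working in a shift of small entropy.

\begin{lemma}\label{lem:anti}
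Fix a chart, an integer $m_0$ and a rational $\chi>0$ such that $Y$ has entropy less than $\chi/(4m_0+2)$. Almost surely, if $\wt A$ fits the chart, the following holds for all large $k$. Consider any crossing in $Y$ with core length $k$, depth at most $k$ and order at most $m_0$. Let $U,V$ be subwords of its $2m$ words, both of length $2n+1$, with $n\ge\sqrt k$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $\partial\Phi/\partial\xi_U\ne0$, then $|\Phi|>e^{-\chi k}\eps_n$.
\item Let $n\le k/4$ and $S=\kappa^{k-2n}$. If the Hessian of $\Phi$ with respect to $(B_U,B_V)$ has norm at least $\theta^{n/2}S$, then $|\Phi|>e^{-2\chi k}\eps_n^3S$.
\end{enumerate}
\end{lemma}
\begin{proof}
For large $k$ there are at most $e^{\chi k/2}$ choices of the crossing and of $U,V$. By the Borel--Cantelli lemma, it suffices to show that each choice fails with probability $O(e^{-\chi k})$.

By~\eqref{eq:value}, $\Phi$ is affine in $\xi_U$, and its slope is $q$ times a signed number of occurrences of $U$. This proves (a).

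For (b), fix all coefficients except $(B_U,B_V)$, which range over a cube of side $2\eps_n$. (If $U=V$, there is a single matrix variable.) Suppose that (b) fails at some point of the cube where $\wt A$ fits the chart. On a complex ball around this point, with radius independent of $k$, all matrices stay in $\cM_{2r}$. At the times $l$ with $n\le l\le k-1-n$, the occurrences of $U$ and $V$ depend only on the core. So Lemma~\ref{lem:cross} bounds the sums of the $F_T$ by $CS$ on the ball. By Vitali's theorem they converge to a holomorphic extension of $\Phi$, whose third derivatives are $O(S)$ on the cube.

Since $\eps_n\le\theta^n$, there is then a direction in which the second derivative of $\Phi$ has modulus at least $\theta^{n/2}S/2$ on the whole cube. On each line with that direction, the set $\{|\Phi|\le\delta\}$ has length at most $C(\delta\theta^{-n/2}/S)^{1/2}$. For $\delta=e^{-2\chi k}\eps_n^3S$, this is at most $Ce^{-\chi k}\eps_n$.
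\end{proof}

To apply (b), we need to know that the state forgets at the same rate along all words of $X$. The argument is of the type used under Boshernitzan's condition in~\cite{DL}.

\begin{lemma}\label{lem:uniform}
Let $X$ be an infinite rigid optimal shift with $\kappa_*>\sqrt\theta$. Let $0<\kappa_1<\kappa_*$ and $\alpha>0$. For all large linear scales $L$, we have $\|N^{(n)}(x)\|\ge\kappa_1^n$ for all $x\in X$ and $\alpha L\le n\le L/2$.
\end{lemma}
\begin{proof}
By unique ergodicity, $\Lambda(N,\mu)=\log\kappa_*$. So $\frac1n\log\|N^{(n)}\|\to\log\kappa_*$ in measure. Suppose the bound fails for some $x$ and $n$, and put $t=\lfloor n/(2\omega)\rfloor$. Fix a rational $\kappa\in(\kappa_*,1)$. Then $\|N^{(j)}\|\le C\kappa^j$, and by Lemma~\ref{lem:chart} and~\eqref{eq:holder}, $N$ varies by $O(\kappa^j)$ when $x_{[-j,j]}$ is fixed.

Let $y\in X$ agree with $x$ on $[-t,n+t)$. Replacing the factors one at a time gives $\|N^{(n)}(y)\|\le\kappa_1^n+C\kappa^{n+t}$. Hence
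\[
\|N^{(n+t)}(\sigma^{-i}y)\|\le C\kappa^t(\kappa_1^n+\kappa^{n+t})\qquad(0\le i<t).
\]
If $\kappa$ is close to $\kappa_*$, this is at most $\kappa_2^{n+t}$ for large $L$, with $\kappa_2<\kappa_*$ independent of $L$. By~\eqref{eq:girth}, the points $\sigma^{-i}y$ fill $t$ disjoint cylinders, each of measure at least $1/(C_1L)$. Their total measure is bounded below, which contradicts convergence in measure.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix a realization for which Proposition~\ref{prop:rigid} holds, and for which Lemma~\ref{lem:anti} holds for each of the countably many choices of its data. Suppose that $\rho(\wt A)>0$ and that an optimal shift $X$ is infinite. Take the crossings of Proposition~\ref{prop:crossing}, and let $\iota\ne0$ be the index of $a^*wb^*$.

In each case below we first choose $\kappa$ and $\chi$. We then choose a chart from Lemma~\ref{lem:chart}, with $K$ so large that $Y=X_K$ satisfies the entropy condition of Lemma~\ref{lem:anti}. This is possible because $X$ has zero entropy. Finally we let $k\to\infty$. By Lemma~\ref{lem:neutral},
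\begin{equation}\label{eq:small}
|\Phi|\le C\kappa^{(1+\alpha)k}.
\end{equation}

\paragraph{Fast forgetting: $\kappa_*\le\sqrt\theta$.}
Choose $\kappa>\sqrt\theta$ and $\chi>0$ with $\kappa^{1+\alpha}<e^{-\chi}\sqrt\theta$. Let $U=a^*wb^*$. If its length is even, add a letter to $b^*$ so that the index stays nonzero. Then $|U|=2n+1$ with $n=k/2+o(k)$.

Occurrences of $U$ that do not extend beyond both ends of the core cancel in~\eqref{eq:value}. Any other occurrence contains a copy of $w$ within $o(k)$ of the core, inside a word of $X$. By~\eqref{eq:girth}, this copy is the core itself. So $\partial\Phi/\partial\xi_U$ is $q$ times the index of $U$. Lemma~\ref{lem:anti}(a) gives $|\Phi|>e^{-\chi k}\theta^{k/2+o(k)}$, contradicting~\eqref{eq:small}.

\paragraph{Slow forgetting: $\kappa_*>\sqrt\theta$.}
Here the coefficient attached to the whole word is too small. Instead, we deflect the state near one end of the core, and read the deflection near the other end. Choose $0<\beta\le\min\{\alpha,1/4\}$ with $\kappa_*^\alpha<\theta^{3\beta}$. Then choose $\kappa$, $\kappa_1$ and $\chi>0$ such that
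\begin{equation}\label{eq:constants}
\kappa^{1+\beta/\omega}<\kappa_1<\kappa_*<\kappa,\qquad\kappa^\alpha<e^{-2\chi}\theta^{3\beta}.
\end{equation}
Put $n=\lfloor\beta k\rfloor$ and $S=\kappa^{k-2n}$. Let $U$ and $V$ be the prefix and the suffix of $a^*wb^*$ of length $2n+1$. They are centered at $i_0=n-s_0$ and $j_0=k-1-n+s_0$. Fix $x\in X$ with $x_{[-s_0,k-1+s_0]}=a^*wb^*$.

\emph{Choice of directions.}
Replace $B_U$ by $B_U+tE$ and $B_V$ by $B_V+t'E'$. At a point $y\in[U]$, to first order in $t$, this multiplies $M_{\wt A}(y)$ on the left by $I+tH(y)$. Here $H(y)$ is the derivative of $\wedge^q$ at the identity in the direction $E(I+B(y))^{-1}$, written in the frame $\Theta(\sigma y)$. It is Lipschitz in $y$. Define $H'$ likewise, and write $J_{ij}(y)$ for the right-hand side of~\eqref{eq:cumulant}, with $H=H(\sigma^iy)$ and $H'=H'(\sigma^jy)$. Let
\[
\bar E=E\,(I+B(\sigma^{i_0}x))^{-1},\qquad\bar E'=E'(I+B(\sigma^{j_0}x))^{-1}.
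\]
We take $\bar E$ to map $E^u$ into $E^s$ and to vanish on $E^s$, at the point $\sigma^{i_0+1}x$. We take $\bar E'$ to map $E^s$ into $E^u$ and to vanish on $E^u$, at the point $\sigma^{j_0+1}x$.

Let $A_u$ and $A_s$ be the restrictions of $\wt A^{(j_0-i_0)}(\sigma^{i_0+1}x)$ to $E^u$ and $E^s$. The kernel of $\Pi$ is the sum of the spaces $\wedge^{q-c}E^u\otimes\wedge^cE^s$, for $c\ge1$. On each of them, the exterior power divided by $\det A_u$ has norm at most $C(\|A_s\|\|A_u^{-1}\|)^c$. For $c=1$ it is the map $P\mapsto A_sPA_u^{-1}$ on $\operatorname{Hom}(E^u,E^s)$. Hence
\[
J_{i_0j_0}(x)=\operatorname{tr}(\bar E'A_s\bar EA_u^{-1}),\qquad\|N^{(j_0-i_0)}(\sigma^{i_0+1}x)\|\le C\|A_s\|\|A_u^{-1}\|,
\]
where for the inequality we also used that the products of $N$ are bounded. Choose $E,E'$ of rank one and norm at most $1$, aligned with the extreme singular vectors of $A_s$ and $A_u$. Lemma~\ref{lem:uniform} then gives
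\begin{equation}\label{eq:signal}
|J_{i_0j_0}(x)|\ge C^{-1}\kappa_1^{j_0-i_0}\ge S\,(\kappa_1/\kappa)^ke^{-o(k)}.
\end{equation}

\emph{The mixed derivative.}
We claim that, at $t=t'=0$,
\begin{equation}\label{eq:hessian}
\partial_t\partial_{t'}\Phi=\iota\,J_{i_0j_0}(x)+O(S\kappa^{n/\omega}).
\end{equation}
We work with finite $T$ and let $T\to\infty$, using Lemma~\ref{lem:analytic}(i) for dominated convergence. Divide time into a left zone $l<n$, a middle zone $n\le l<k-n$, and a right zone $l\ge k-n$. Give each zone its own complex copies of $t$ and $t'$. If the left variables vanish, or if the right variables vanish, Lemma~\ref{lem:cross} bounds the resulting value by $C\kappa^{k-n}$ on a fixed polydisc. By Cauchy's estimate, all second derivatives are $O(S\kappa^n)$, except those pairing a left variable with a right variable.

These remaining derivatives are signed sums of terms~\eqref{eq:cumulant}, over the $2m$ points $y=y_c^\pm$ and over times $i<n$ and $j\ge k-n$. Each term is $O(\kappa^{j-i})$. There are three kinds.
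\begin{itemize}[leftmargin=*]
\item \emph{The word $V$ occurs at $i$ and $U$ occurs at $j$.} These terms contain the row $\ell_{j+1}(y)H(\sigma^jy)$. The corresponding row at $\sigma^{i_0}x$ is zero, because $\bar E$ has its range in $E^s$. Both $\sigma^jy$ and $\sigma^{i_0}x$ lie in $[U]$, so by~\eqref{eq:holder} the row is $O(\kappa^n)$. These terms sum to $O(S\kappa^n)$.
\item \emph{The word $U$ occurs at $i$ and $V$ at $j$, with $(i,j)\ne(i_0,j_0)$.} An occurrence of $U$ at $i$ places a copy of $w_{[0,n-1]}$ at position $i-i_0<s_0$. By~\eqref{eq:girth}, either $i=i_0$ or $i\le i_0-n/\omega$. Similarly, either $j=j_0$ or $j\ge j_0+n/\omega$. These terms sum to $O(S\kappa^{n/\omega})$.
\item \emph{The word $U$ occurs at $i_0$ and $V$ at $j_0$.} This happens exactly when $y$ agrees with $x$ on $[-s_0,k-1+s_0]$. Replacing the factors of~\eqref{eq:cumulant} one at a time and using~\eqref{eq:holder}, we get $J_{i_0j_0}(y)=J_{i_0j_0}(x)+O(S\kappa^n)$. The signed number of such $y$ is $\iota$.
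\end{itemize}
This proves~\eqref{eq:hessian}.

By~\eqref{eq:constants} and~\eqref{eq:signal}, the first term of~\eqref{eq:hessian} exceeds $S\kappa^{n/\omega}$ by a factor exponential in $k$. Since $\kappa^{n/\omega}\ge\theta^{n/2}$, the hypothesis of Lemma~\ref{lem:anti}(b) holds for large $k$. We obtain $|\Phi|>(\kappa e^{-2\chi}\theta^{3\beta})^ke^{-o(k)}$. By~\eqref{eq:constants}, this contradicts~\eqref{eq:small}.

Thus $X$ is finite, and it is an optimal periodic orbit. \qed

\section{Examples: Switched Linear Systems}\label{sec:examples}
The exceptional sets in our results cannot be removed, even for switched systems.

\begin{example}[An aperiodic worst case]
Let $A$ be one of the pairs of $2\times2$ matrices without the finiteness property constructed in~\cite{BM,BTV}. Theorem~\ref{thm:lock} shows that an arbitrarily weak random dependence on the neighboring modes, fading at any prescribed exponential rate, almost surely replaces its aperiodic worst case by a robust periodic one.
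\end{example}

\begin{example}[Slow convergence of the De Bruijn criteria]
This is a variant of the system without Riemannian extremal norm in~\cite{BG}. On $\{a,b\}^\Z$, let
\[
A(a)=\begin{bmatrix}0&-1\\1&0\end{bmatrix},\qquad A(b)=\begin{bmatrix}1&0\\1&0\end{bmatrix}.
\]
Neither matrix increases the maximum norm, so $\rho(A)=1$. Suppose $\gamma$ is feasible in the definition of $\rho_K(A)$, and let $Q$ be the matrix of the node $a^{2K}$. The loop at this node gives $A(a)^\top QA(a)\preceq\gamma^2Q$, so the condition number of $Q$ is at most $\gamma^2$. A single letter $b$ traverses the window in $2K+1$ steps, and the product along them has Euclidean norm $\sqrt2$. Hence $\sqrt2\le\gamma^{2K+2}$, that is,
\[
\rho_K(A)\ge2^{1/(4K+4)}.
\]
The error is at least of order $1/K$, and~\eqref{eq:lyap} has no continuous solution. By Corollary~\ref{cor}(c), after an arbitrarily small random gain the error is almost surely exponentially small in $K$.
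\end{example}

\section{Conclusions}
We proved that a linear system with fading memory, in any dimension and on any sofic shift, almost surely has a periodic worst case, and that this orbit is unique and robust when the growth rate is nonzero. On shifts of finite type, quadratic Lyapunov functions of the past and the future then certify the exact growth rate, and their finite-window versions converge exponentially.

Two questions remain. The first is to remove the memory from the perturbation, which is Maesumi's original conjecture. Both Proposition~\ref{prop:rigid} and Lemma~\ref{lem:anti} would need a substitute. The second is to bound the probability that the optimal period is large, as our arguments are not effective.

\appendix
\section{Technical Proofs}
\subsection{Proof of Lemma~\ref{lem:basic}}\label{app:basic}
Take a deterministic presentation of $Z$, and let $T(w)$ be the set of end nodes of paths labeled by $w$. We have $T(vw)\subseteq T(w)$ and $|T(wv)|\le|T(w)|$. Choose $w_0\in\cL(X)$ minimizing $|T(w_0)|$, which is positive. For large $K$, every word of $X$ of length at least $K$ contains $w_0$, and so attains this minimum. Thus $T(w)=T(w')$ whenever $w\in\cL_{K+1}(X)$ has suffix $w'$ of length $K$. By induction on the length, every longer word of $X_K$ has the same set $T$ as its suffix of length $K$. This set is nonempty, so $X_K\subseteq Z$ by compactness.

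Now let $2jK<\gi(K)$, and cut a word of $\cL_{jK}(X)$ into $j$ blocks of length $K$. The blocks are distinct. Moreover, their set determines their order: two blocks occurring in both orders would give a closed path of length at most $2jK$. If $h$ is the entropy of $X$, then
\[
e^{hjK}\le\np(jK)\le\binom{\np(K)}j\le(e\,\np(K)/j)^j .
\]
Hence $j\le e\,\np(K)e^{-hK}=e^{o(K)}$. \qed

\subsection{Proof of Lemma~\ref{lem:bounded}}\label{app:bounded}
Passing to the shift of edge sequences of a presentation, we may assume that two points with the same symbol at time $0$ can be spliced. Fix $z$, $n$ and a vector $v_0$, and put $v_j=A^{(j)}(z)v_0$ and $t_j=\phi_j(z)$. Assume $v_n\ne0$, and set
\[
b_j=\log\sup_{m\ge0}e^{-\eta\phi_m(\sigma^jz)}|A^{(m)}(\sigma^jz)v_j| .
\]
Then $b_j=\log|v_j|+O(1)$ and $b_{j+1}-b_j\le\eta(t_{j+1}-t_j)$.

\emph{Good times.}
Call $[i,i']\subseteq[0,n]$ a \emph{drop} if $b_{i'}-b_i<-\eta(t_{i'}-t_i)$. Call $j<n$ \emph{good} if no drop contains $[j,j+1]$. A maximal run of steps which are not good is a union of drops. A minimal subcover splits into two families of non-overlapping drops, and one family carries at least half of the increase of $t$ over the run. So the net change of $b$ over the run is at most $0$. Consequently $b$ increases by at most $\eta$ between consecutive good times, before the first one, and after the last one.

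We will find a finite partition of $Z\times\{v:|v|=1\}$, independent of $z,n,v_0$, with the following property. If $j<j'$ are good and the pairs $(\sigma^jz,v_j/|v_j|)$ and $(\sigma^{j'}z,v_{j'}/|v_{j'}|)$ lie in the same cell, then $|v_{j'}|\le2|v_j|$. This proves the lemma. Indeed, jump from a good time to the last good time in the same cell, then move to the next good time, and repeat. Each cell is used at most once, so $b_n-b_0$ is bounded.

\emph{Products between good times.}
Normalize $|v_j|=1$ and assume $G=|v_{j'}|\ge1$. Let $p=j+i\le p'=j'-i'$, with $i,i'\ge0$. The growth assumption and the goodness of $j$ and $j'$ give, for $p\le l\le p'$,
\[
|v_p|\le Ce^{\eta i},\qquad|v_l|\ge C^{-1}e^{-\eta i-\eta(t_l-t_p)},\qquad|v_{p'}|\le Ce^{\eta i'}G .
\]
For a unit vector $w$, write $A^{(l-p)}(\sigma^pz)w=c_lv_l+w_l$ with $w_l\perp v_l$. The bound on $\wedge^2$ gives $|w_l|\le Ce^{2\eta i-(\gamma-\eta)(t_l-t_p)}$. If $l<l'$ and $t_{l'}-t_l\le2$, then
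\[
|c_{l'}-c_l|\le C|w_l|/|v_{l'}|\le Ce^{3\eta i-(\gamma-2\eta)(t_l-t_p)} .
\]
Cut $[p,p']$ into blocks over which $t$ increases by at most $2$ and, except for the last block, by at least $1$. Summing over the blocks, and using $|c_p|\le Ce^{\eta i}$, we get $|c_{p'}|\le Ce^{3\eta i}$. Therefore
\begin{equation}\label{eq:inner}
\|A^{(p'-p)}(\sigma^pz)\|\le CGe^{3\eta(i+i')}.
\end{equation}

\emph{Closing.}
Let each cell fix the symbols in $[-m,m]$ and have diameter at most $\delta$ in the sphere. Let $y$ be the periodic point repeating $z_{[j,j'-1]}$, and let $P=j'-j$. It agrees with $\sigma^jz$ on $[-m,P+m]$. Pass from $A^{(P)}(\sigma^jz)$ to $A^{(P)}(y)$ by replacing the factors one at a time, from the two ends inwards. Use~\eqref{eq:inner} for the inner block and the growth assumption for the outer blocks. A factor at distance $i$ from the nearer end contributes at most $CG\theta^{m+i}e^{8\eta i}$, so the total error is at most $CG\theta^m$.

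Thus $T=A^{(P)}(y)/G$ satisfies $\|T\|\le C$ and $|Tv_j-v_j|\le\delta+C\theta^m$, with $C$ independent of $m$ and $\delta$. The spectral radius is uniformly continuous on bounded sets. So, for $m$ large and $\delta$ small, $T$ has spectral radius at least $1/2$. Since $\rho(A)\le1$, we get $G\le2$. \qed

\subsection{Proof of Theorem~\ref{thm:lock}}\label{app:lock}
Call a matrix \emph{simple} if its eigenvalues of maximal modulus are nonzero and consist of one simple real eigenvalue, or of one simple conjugate pair whose argument is not a rational multiple of $\pi$. For an orbit $O$ of least period $p$, let $\phi$ be the indicator of the points $z$ such that $z_{[-p,p]}$ is not a word of $O$.

\begin{lemma}\label{lem:lock}
Let $O$ be optimal for $A_0\in\cH_\theta$, and suppose that $A_0^{(p)}$ is simple on $O$. For every $\delta>0$, the system $A_1=e^{-\delta\phi}A_0$ has a neighborhood in which (1) and (2) of Theorem~\ref{thm:lock} hold.
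\end{lemma}
\begin{proof}
Normalize $\rho(A_0)=1$. For $A'$ near $A_1$, put $\bar A=e^{-\Lambda(A',\mu_O)}A'$.

\emph{Step 1: norms near $O$.}
Along $O$, the spectral projections $\Pi$ onto the leading eigenvalues are invariant and have rank $1$ or $2$. There are Euclidean norms $|\cdot|_o$, for $o\in O$, in which $\Pi$ is orthogonal, and $\bar A$ is isometric on its range and strictly contracting on its kernel. They can be chosen to depend continuously on $A'$.

If $\phi(z)=0$, let $o(z)\in O$ be the point with the same word on $[-p,p]$. Let $n_\pm(z)\le\infty$ be the least $i\ge0$ with $z_{\pm i}\ne o(z)_{\pm i}$, and define
\[
\|v\|_z=\exp\big(C_0(\theta^{n_-(z)}-\theta^{n_+(z)})\big)\,|v|_{o(z)} .
\]
If $\phi(z)=\phi(\sigma z)=0$, the exponent decreases from $z$ to $\sigma z$ by at least $C_0(1-\theta)\dist(z,o(z))$. For large $C_0$, such steps of $\bar A$ therefore have norm at most $1$. In particular, $\|A_0^{(n)}\|\le Ce^{C\phi_n}$.

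\emph{Step 2: leaving $O$ is costly.}
For $0\le q\le d+1$, let $\chi_q$ be the infimum of the $\chi\ge0$ for which $e^{-\chi\phi_n}\|{\wedge^q}A_0^{(n)}\|$ is bounded. Then $\chi_q\le q\chi_1<\infty$. Suppose $\chi_1>0$, and let $q$ be maximal with $\chi_q=q\chi_1$. Then $\chi_{q-1}+\chi_{q+1}<2\chi_q$. For small $\eta$, Lemma~\ref{lem:bounded} applies to $e^{-(\chi_q-\eta/2)\phi}\wedge^qA_0$, which contradicts the definition of $\chi_q$. So $\chi_1=0$, and
\begin{equation}\label{eq:cost}
\|A_1^{(n)}\|\le Ce^{-\delta\phi_n/2}.
\end{equation}

\emph{Step 3: excursions.}
For large $L$, let $W$ be the set of $z$ such that $z_{[-L,L]}$ is a word of $O$. An \emph{excursion} is an orbit segment from a point $z\in W$ with $\sigma z\notin W$ to its first return to $W$. Its \emph{gain} is the norm of the product of $\bar A$ along it, in the norms of Step~1. We first take $A'=A_1$. We claim that, for a suitable $R$ and all large $L$, the gains of any $R$ consecutive excursions have product at most $1/2$.

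An excursion lasts more than $2L-p$ steps. Let $E$ be the product obtained by omitting its first and last $\lfloor L/2\rfloor$ steps. By~\eqref{eq:cost}, $E$ is bounded, and it includes a time with $\phi=1$. As $L\to\infty$, each omitted part is within $o(1)$ of $\Pi$ followed by an isometry. So the gain is $\|\Pi E\Pi\|+o(1)$, uniformly.

Between the shortened products $E_1,\dots,E_R$ of consecutive excursions, the sequence follows $O$ for a long time. If the presentation of $Z$ has $c$ nodes, we can insert there any multiple of $c!$ periods and remain in $Z$. This changes each $E_i$ by $o(1)$. If $\Pi$ has rank $2$, the insertions produce a dense set of rotations, and we use them to align the top singular vectors of the $\Pi E_i\Pi$. In rank $1$ they are already aligned. The resulting product has norm at least $\prod_i\|\Pi E_i\Pi\|-o(1)$, and at most $Ce^{-\delta R/2}$ by~\eqref{eq:cost}. Taking $Ce^{-\delta R/2}\le1/4$ proves the claim. If $Z$ is of finite type, one excursion can be repeated $R$ times. The same argument then shows that every single gain is at most a constant less than $1$.

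\emph{Step 4: robustness.}
Fix such an $L$. Every time spent outside $W$ is within $L$ of a time with $\phi=1$. By~\eqref{eq:cost}, products along segments outside $W$ decay exponentially with their length. This property persists for $A'$ near $A_1$, because it can be checked at one fixed length. Long excursions thus have uniformly small gains, and the gains of short ones depend continuously on $A'$. So the bounds of Step~3 persist, with slightly larger constants that are still less than $1$.

Steps inside $W$ have norm at most $1$. Grouping the excursions in blocks of $R$, we obtain $a>0$ such that
\[
\|\bar A^{(n)}(z)\|\le C\exp\big(-a\,\#\{0\le j<n:\sigma^jz\notin W\}\big).
\]
Hence $O$ is optimal for $A'$, and every optimal measure is carried by $W$. The only such invariant measure is $\mu_O$. This proves (1).

\emph{Step 5: the Lyapunov function.}
Let $Z$ be of finite type. On $W$, let $Q(z)$ be the matrix of the form $\|\cdot\|_z^2$. Outside $W$, define
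\[
Q(z)=\bar A(z)^\top Q(\sigma z)\bar A(z)+\eta I,
\]
iterating until the orbit enters $W$, or indefinitely if it never does. The terms decay exponentially, so $Q$ is well defined and positive definite. If two points agree on $[-m,m]$, their first $m/2$ terms differ by $O(\theta^{m/2})$ and the remaining terms are exponentially small. So $Q$ is H\"older.

Inequality~\eqref{eq:lyap} holds outside $W$ by definition, and for steps inside $W$ by Step~1. At a step leaving $W$, we have $\bar A(z)^\top Q(\sigma z)\bar A(z)\preceq g^2Q(z)+C\eta I$, where $g<1$ bounds the gains. So it also holds there when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lock}]
Since $\rho(A)>0$, Lemma~\ref{lem:chart} provides a periodic orbit along which the product of $A$ is not nilpotent. The trace of a suitable power of this product is a nonzero polynomial in the gains along the orbit, and these gains have a joint density. So $\rho(\wt A)>0$ almost surely. By Theorem~\ref{thm:main}, $\wt A$ almost surely has an optimal periodic orbit. There are countably many periodic orbits, so we may fix one, $O$, and work on the event that it is optimal.

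For $o\in O$, the word $u=o_{[-p,p]}$ occurs once per period. With all coefficients except $B_u$ fixed, $\wt A^{(p)}(\sigma o)=GT$, where $T$ is fixed and $G$ has a density. If $T\ne0$, write $T=T_1T_2$, with $T_1$ injective and $T_2$ surjective. The nonzero eigenvalues of $GT$ are those of $T_2GT_1$, which has a density. Almost every real matrix is simple, so $GT$ is almost surely simple.

Finally, $\phi$ is a sum of indicators $1_{[v]}$ with $|v|=2p+1$. So $t\mapsto e^{t\phi}\wt A$ is a line in the space of the coefficients $\xi_v$. Along it, the product on $O$ is constant and $\rho$ is nondecreasing. The set of $t$ for which $O$ is optimal is thus an interval unbounded from below, and Lemma~\ref{lem:lock} applies at each of its interior points. The exceptional set meets each such line in at most one point, so it has probability zero by Fubini's theorem.
\end{proof}

\end{document}
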